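\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\saw}[1]{\langle #1\rangle}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}

\title{Twisted Doubles and Double Twist Knots in the Topological Concordance Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

A knot in $S^3$ is {\em slice} if it bounds a locally flat disk in $B^4$,
and {\em rationally slice} if it bounds such a disk in some rational
homology ball. Dividing out these two classes of knots gives the
topological concordance group $\C$ and its quotient $\C_\Q$. The twist
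knots $T_k$, which are the $k$--twisted doubles of the unknot, have long
been a test case for these groups. They realize every order that occurs in
Levine's algebraic concordance group \cite{Le}, and they include the first
algebraically slice knots that were shown not to be slice \cite{CG2}. The
unknot $T_0$, the figure--eight knot $T_1$ and the stevedore knot $T_2$ have
finite order. In this paper we prove that all the other twist knots are
linearly independent in $\C_\Q$, and hence in $\C$.

In the smooth concordance group their independence follows from Lisca's
work on sums of lens spaces \cite{Lis}, which does not apply to locally flat
disks. In $\C$ the problem has been approached one algebraic order at a
time. Jiang \cite{J} found an independent family of algebraic order one, and
Livingston and Naik \cite{LN} found one of order four. Tamulis \cite{T}
proved independence for $k\geq3$ with $4k+1$ prime, both for twist knots and
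for the twisted doubles of an algebraically slice knot. Kim \cite{Ki} showed
that the algebraically slice twist knots other than $T_0$ and $T_2$ are
independent, as are all but finitely many of the algebraically slice doubles
of any given knot. Davis \cite{D1,D2} proved that the twist knots of
algebraic order two are independent with twelve possible exceptions, and
Iltgen \cite{I} showed that each $T_k$ with $k\geq3$ has infinite order. Lee
found an infinite independent family of twist knots in $\C_\Q$ \cite{L1},
and determined which double twist knots are rationally slice in the smooth
category \cite{L2}.

The first section contains our main theorem and two corollaries that go
beyond twist knots. One gives all concordance relations among the double
twist knots, that is, the two--bridge knots of genus one. The other concerns
the twisted doubles $T_k(J)$ of an arbitrary knot $J$. Those with
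$k\neq0,1$ are linearly independent after at most one is removed, and the
possible exception is identified. Both corollaries hold in $\C_\Q$ as well
as in $\C$. We do not treat two--bridge knots of higher genus.

The obstruction is developed in the second section. We cut a long piece out
of the infinite cyclic cover of a disk exterior. The Casson--Gordon invariant
of its boundary stays bounded as the piece grows. It is also, up to an error
that we control, a sum of translates of one explicit function of the
character. The Fourier coefficients of that function are given by rational
functions on lattices, and the obstruction comes from their poles.

Several ideas here are borrowed. Bounding signatures along growing covers
goes back to Casson and Gordon \cite{CG2}. For a single algebraically slice
knot of genus one, conditions on orbit sums and on the integral of a
signature function are due to Cooper \cite{Cp}; see also \cite{GL} and
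\cite{COT2}. In that setting Cochran and Davis \cite{CD} cut open a
null--bordism to obtain a coboundary equation for the signature. The
signatures of Cimasoni and Florens \cite{CF} were applied to twist knots in
\cite{D2}, and separating summands by their Alexander polynomials is the
theme of \cite{Ki}.

\section{Twisted Doubles and Double Twist Knots}

Manifolds are oriented, and 4--manifolds are topological. For a knot $J$,
let $\sigma_J(\theta)$ be the Levine--Tristram signature at
$e^{2\pi i\theta}$, and put $\rho(J)=\int_0^1\sigma_J(\theta)\,d\theta$. The
right--handed trefoil has $\rho=-4/3$.

Let $a$ and $b$ be non--zero integers and let $J$ and $J'$ be knots. Plumb
together an annulus with core $J$ and framing $a$ and an annulus with core
$J'$ and framing $b$. We write $K_{a,b}(J,J')$ for the boundary, with either
orientation. Its Seifert matrix and Alexander polynomial are
\[ \begin{pmatrix}a&1\\0&b\end{pmatrix}\qquad\text{and}\qquad
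\Delta_k=k(t-1)^2-t,\qquad\text{where } k=-ab. \]
Its concordance inverse is $K_{-a,-b}(\bar J,\bar J')$, where the bar
denotes the mirror image. When $J$ and $J'$ are the unknot $O$ we get the
{\em double twist knot} $K_{a,b}=K_{b,a}$. The $k$--twisted double of $J$ is
$T_k(J)=K_{-1,k}(O,J)$, and $T_k=K_{-1,k}$.

Polynomials $\Delta_k$ with different $k$ are coprime. The polynomial
$\Delta_k$ is reducible over $\Q$ exactly when $4k+1$ is a square, that is,
when $k=m(m-1)$ for some $m\geq2$. If $4k+1$ is not a square, put
\[ r(a,b)=\frac13\left(a+b+\frac1a+\frac1b\right). \]
If $k=m(m-1)$, put instead
\[ r(a,b)=\frac13\left(a+b+\frac1a+\frac1b
+\frac{\gcd(a,m-1)^2}{a(m-1)}-\frac{\gcd(a,m)^2}{am}\right). \]
In both cases $r(-a,-b)=-r(a,b)$. We call $K_{a,b}(J,J')$ {\em exceptional}
if both of the following hold:
\begin{enumerate}
\item $a+b=0$, or $4k+1$ is a square;
\item $r(a,b)+\rho(J)+\rho(J')=0$.
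\end{enumerate}

\begin{thm}\label{main}
Take any family of non--exceptional knots $K_{a,b}(J,J')$ with
$0<|a|\leq b$, containing at most one knot for each pair $(a,b)$. The knots
$J$ and $J'$ may depend on the pair. Then the family is linearly independent
in $\C_\Q$, and hence in $\C$.
\end{thm}

Some preparation is needed. Let $K$ be a knot and $M$ its zero surgery. A
{\em filling} of $K$ is a compact connected 4--manifold $W$ with
$\partial W=M$, together with a homomorphism $\phi\colon H_1(W)\to\Z$ taking
the meridian to $1$, such that the associated infinite cyclic cover
$\tilde W$ has finite--dimensional rational homology.

\begin{lem}\label{filling}
If $K$ is rationally slice, then some positive multiple of $K$ has a
filling.
\end{lem}

\begin{proof}
The exterior $W_0$ of the disk has boundary $M$ and the rational homology of
a circle. There is an epimorphism $H_1(W_0)\to\Z$ taking the meridian to some
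$c\geq1$. By Milnor's exact sequence \cite{M}, the corresponding infinite
cyclic cover has finite--dimensional rational homology.

The $c$--fold cyclic cover of $W_0$ has the same infinite cyclic cover. Its
boundary consists of $c$ copies of $M$, and each meridian now maps to $1$.
Join these copies by attaching $c-1$ copies of $S^1\times D^2\times[0,1]$
along the surgery solid tori, matching the meridians of $K$. The new boundary
is the zero surgery on $\#_cK$. Up to homotopy, we have added only $c-1$
arcs to the infinite cyclic cover.
\end{proof}

Now suppose that
\[ K=\#_iK_i,\qquad K_i=K_{a_i,b_i}(J_i,J_i'),\qquad k_i=-a_ib_i, \]
and that $K$ has a filling $W$. The rational Alexander module of $K$ is
\[ A=H_1(\tilde M;\Q)=\bigoplus_iA_i,\qquad
A_i\cong\Q[t^{\pm1}]/(\Delta_{k_i}). \]
The $A_i$ are non--singular and mutually orthogonal for the Blanchfield
form. Put $Q=H_1(\tilde W;\Q)$. Let $P$ be the kernel of $A\to Q$, and let
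$Q_i$ be the image of $A_i$.

The Blanchfield form vanishes on $P\times P$, by the same argument as for
slice knots (see \cite[Theorem 4.4]{COT1}). Indeed, an element of $P$ is the
boundary of a class in the torsion module $H_2(\tilde W,\tilde M;\Q)$, so its
pairing with $z\in A$ depends only on the image of $z$ in $Q$. In particular
$Q_i\neq0$. As a rational vector space, $Q_i$ is therefore a plane or a
line, and it can be a line only if $4k_i+1$ is a square.

For $d\geq2$, let $\nu_d(a,b)$ be the number of entries of $(a,b)$ equal to
$d$, minus the number equal to $-d$. The following proposition is proved in
Section \ref{signatures}.

\begin{prop}\label{obstruction}
Let $\Pi$ be one of the modules $Q_i$, let $I=\{i\mid Q_i=\Pi\}$, and let
$k$ be the common value of $k_i$ for $i\in I$.

{\rm(a)} If $\Pi$ is a plane and $|k|\geq2$, then
$\sum_{i\in I}\nu_d(a_i,b_i)=0$ for every $d\geq2$.

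{\rm(b)} If $\Pi$ is a simple module, $k>0$, and $Q_i\cap\Pi=0$ for all
$i\notin I$, then
\[ \sum_{i\in I}\big(r(a_i,b_i)+\rho(J_i)+\rho(J_i')\big)=0. \]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that a non--trivial linear combination $K$ is rationally slice. By
Lemma \ref{filling} we may assume that it has a filling. Write
$K=\#_iK_i$, where each $K_i$ is a member of the family or the inverse of
one, and no member occurs together with its inverse.

The value $k_i=-1$ does not occur. It could come only from the member with
$(a,b)=(1,1)$, which has the Seifert matrix of a trefoil. The signature
function of $K$ would then jump at $\theta=1/6$, whereas that of a rationally
slice knot vanishes off a finite set \cite{Ch}.

We claim that $a_i+b_i=0$ whenever $Q_i$ is a plane. If not, then
$(a_i,b_i)=\pm(a,b)$ with $|a|\leq b$ and $a+b\neq0$, and we have
$|k_i|\geq2$ and $b\geq2$. Here $\nu_b(a,b)$ is $1$ or $2$, while $\nu_b$
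vanishes on every other pair of the family with the same product. All copies
of this member occur in $K$ with the same sign. So the sum in Proposition
\ref{obstruction}(a), with $\Pi=Q_i$ and $d=b$, is non--zero. This
contradiction proves the claim.

Let $k$ be one of the $k_i$. Suppose first that $4k+1$ is not a square. Then
each $Q_i$ with $k_i=k$ is a plane and a simple module. By the claim, $k>0$
and the corresponding summands are all copies of one knot with $a+b=0$. Let
$\Pi$ be one of these planes. Any other $Q_i$ meets $\Pi$ in zero, by
simplicity or by coprimality. Proposition \ref{obstruction}(b) now says that
this knot is exceptional, a contradiction.

Suppose next that $4k+1$ is a square. Since $4a^2+1$ is not a square for
$a\neq0$, the claim shows that each $Q_i$ with $k_i=k$ is a line. So
$P\cap A_i$ is a line for each such $i$, and these lines span half of
$A'=\bigoplus_{k_i=k}A_i$. The isotropic subspace $P\cap A'$ has at most
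half the dimension of $A'$, so it equals their span. Hence the lines $Q_i$
with $k_i=k$ are linearly independent. Proposition \ref{obstruction}(b)
applies to each of them with $I=\{i\}$, and shows that $K_i$ is exceptional.
This is again a contradiction.
\end{proof}

\begin{cor}\label{doubletwist}
The subgroup of $\C$ generated by the double twist knots is
\[ \bigoplus_{0<|a|\leq b,\ a+b\geq2}\Z\,K_{a,b}\ \oplus\
\bigoplus_{b\geq1}(\Z/2)\,K_{-b,b}. \]
The first summand injects into $\C_\Q$. A connected sum of double twist knots
is slice if and only if it is smoothly slice. In particular, the twist knots
$T_k$ with $k\in\Z\setminus\{0,1,2\}$ are linearly independent in $\C$ and
in $\C_\Q$.
\end{cor}

\begin{proof}
Up to inverses, it is enough to consider pairs with $0<|a|\leq b$. If
$a+b=1$, the curve of class $(1,-1)$ on the Seifert surface is an unknot with
framing zero, so $K_{a,b}$ is smoothly slice. If $a+b=0$, then $K_{a,b}$ is
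isotopic to its inverse, so twice it is smoothly slice.

If $a+b\geq2$, then $K_{a,b}$ is not exceptional. We need only check this
when $k=m(m-1)$, in which case $a<0$. Since
$\gcd(a,m-1)^2\leq|a|(m-1)$, we get $3r(a,b)>a+b-2\geq0$. By Theorem
\ref{main}, these knots are independent in $\C_\Q$.

Given any relation in $\C$, doubling it now shows that the knots with
$a+b\geq2$ have coefficient zero. The polynomials $\Delta_{b^2}$ are
irreducible and distinct, so the Fox--Milnor condition forces the
coefficient of each $K_{-b,b}$ to be even. Thus every relation follows from
the smooth ones above. Finally, $T_k=K_{-1,k}$ for $k\geq3$, and
$T_k=-K_{1,-k}$ for $k<0$.
\end{proof}

\begin{cor}\label{doubles}
For each integer $k$ let $J_k$ be any knot. From the set of twisted doubles
$T_k(J_k)$, remove
\begin{enumerate}
\item the knot with $k=0$;
\item the knot with $k=1$, if $\rho(J_1)=0$;
\item each knot with $k=m(m-1)$, $m\geq2$, for which $3\rho(J_k)=2-k$.
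\end{enumerate}
The remaining knots are linearly independent in $\C$ and in $\C_\Q$.
\end{cor}

\begin{proof}
We have $r(-1,1)=0$. For $k=m(m-1)$ we have
\[ 3r(-1,k)=k-2+\frac1k-\frac1{m-1}+\frac1m=k-2. \]
So the remaining knots are not exceptional. Replace those with $k<0$ by their
inverses and apply Theorem \ref{main}.
\end{proof}

Thus, when $k\neq1$ and $4k+1$ is not a square, every $k$--twisted double of
every knot has infinite order. For a fixed companion $J$, the only $k\geq2$
that might have to be removed is $2-3\rho(J)$. With the untwisted double set
aside, this proves a conjecture of Collins \cite{Cl} on the algebraically
slice doubles of $J$. If $J$ is algebraically slice, only $k=0,1,2$ are
removed, which extends the result of \cite{T} to all other $k$.

None of the three exclusions can be dropped. Untwisted doubles are slice
\cite{FQ}, and $T_1$ has order two. The Seifert surface of $T_{m(m-1)}(J)$
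carries an essential curve of framing zero which is the connected sum of $J$
and the $(m-1,-m)$ torus knot \cite[Section 5]{Ki}. So this double is slice
when $J$ is the $(m-1,m)$ torus knot.

\section{Signatures of the Infinite Cyclic Cover}\label{signatures}

Let $N$ be a closed 3--manifold, and let $\chi\colon H_1(N)\to\R/\Z$ be a
character of prime order $p$. If $N=\partial V$ and $\chi$ extends to a
character of order $p$ on $V$, the Casson--Gordon invariant \cite{CG1} is
\[ \sigma(N,\chi)=\sign_\chi V-\sign V, \]
where $\sign_\chi$ is the signature with coefficients twisted by
$e^{2\pi i\chi}$. This holds for topological $V$, because the rational
bordism group of topological 4--manifolds over $B(\Z/p)$ is detected by the
signature. The twisted chain complex of $V$ is defined over $\Z[\zeta_p]$,
and it reduces modulo $1-\zeta_p$ to the chain complex with coefficients in
$\Z/p$. Ranks of boundary maps can only drop on reduction, so
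\begin{equation}\label{betti}
|\sigma(N,\chi)|\leq2\dim H_2(V;\Z/p).
\end{equation}

We compute $\sigma(N,\chi)$ using the multivariable signature $\sigma_L$ of a
link $L$, with one variable for each component \cite{CF}. This is the
signature of a Hermitian form on the first homology of a C--complex for $L$.
It is additive under split union, and a crossing change between different
components alters it by at most one
\cite[Section 2 and the proof of Theorem 3.1]{CCZ}.

\begin{thm}[Theorem 6.7 of \cite{CF}]\label{CF}
Let $N$ be surgery on a framed link $L$ with linking matrix $\Lambda$.
Suppose that $\chi$ has prime order and takes the $j$th meridian to
$\theta_j\in(0,1)$ for each $j$. Put $\omega_j=e^{2\pi i\theta_j}$. Then
\[ \sigma(N,\chi)=\sigma_L(\omega)-\sum_{j<l}\Lambda_{jl}-\sign\Lambda
+2\sum_{j,l}(1-\theta_j)\theta_l\Lambda_{jl}. \]
\end{thm}

Let $\saw\theta$ be the odd function on $\R/\Z$ that equals
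$\theta-\frac12$ on $(0,1)$. The formula can be rewritten as
\begin{equation}\label{surgery}
\sigma(N,\chi)=\sigma_L(\omega)-\sign\Lambda
+2\sum_j\Lambda_{jj}\big(\tfrac14-\saw{\theta_j}^2\big)
-4\sum_{j<l}\Lambda_{jl}\saw{\theta_j}\saw{\theta_l}.
\end{equation}

\subsection{Calculating the Signatures}

Let $U\cup X\cup Y$ be the Borromean rings, drawn so that $U$ bounds a genus
one surface with two untwisted bands, encircled by $X$ and $Y$. Give $X$ and
$Y$ framing zero. Add a meridian $X'$ of $X$, tied locally into $J$ and with
framing $a$. Add a meridian $Y'$ of $Y$, tied locally into $J'$ and with
framing $b$. Sliding the bands over $X'$ and $Y'$ and cancelling shows that
surgery on $X\cup X'\cup Y\cup Y'$ turns $U$ into $K_{a,b}(J,J')$. In the
solid torus complementary to $U$, the link $X\cup Y$ is the Bing double of
the core.

For $K=\#_iK_i$ we use one such four--component link for each $i$, placed
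along parallel copies of the core. Call their union $L$. Then $M$ is surgery
on $L\subset S^1\times S^2$, and $\tilde M$ is surgery on its preimage
$\tilde L\subset\R\times S^2$, with the same framings. We regard
$\R\times S^2$ as $S^3$ with two points removed.

Each Bing double lifts to an infinite chain. Its two clasps have opposite
signs, so we may choose lifts and orientations such that $X_i$ links $Y_i$
with sign $+1$ and links $tY_i$ with sign $-1$. Orient $X_i'$ and $Y_i'$ to
link $X_i$ and $Y_i$ positively. Let $x_i,y_i,u_i,v_i\in A_i$ be the
meridians of $X_i,Y_i,X_i',Y_i'$. Dropping the index $i$, the surgery
relations are
\[ x=-au,\qquad y=-bv,\qquad u=(t-1)y,\qquad v=(t^{-1}-1)x. \]
So each of the four classes generates $A_i$, and each has non--zero image in
$Q$. We use the same letters for the images. On $A_i$ the operator
$w=t(t-1)^{-1}$ satisfies
\begin{equation}\label{w}
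\begin{gathered}
w^2=w+k,\qquad t=w^2/k,\qquad t^{-1}=(w-1)^2/k,\\
y=(w-1)u,\qquad ty=wu.
\end{gathered}
\end{equation}

Give $Q$ the discrete topology, and let $\hat Q=\Hom(Q,\R/\Z)$ be its compact
dual, with Haar measure of total mass one. Define
\[ f_{a,J}(\theta)=2a\big(\tfrac14-\saw\theta^2\big)
+4\saw\theta\saw{a\theta}+\sigma_J(\theta), \]
and, for $\chi\in\hat Q$,
\begin{multline}\label{F}
F_i(\chi)=f_{a_i,J_i}(\chi(u_i))+f_{b_i,J_i'}(\chi(v_i))\\
-4\saw{\chi(x_i)}\saw{\chi(y_i)}+4\saw{\chi(x_i)}\saw{\chi(ty_i)}.
\end{multline}
Put $F=\sum_iF_i$. For a function $H$ on $\hat Q$, write $\bar H$ for its
mean and $H^{(n)}(\chi)=\sum_{j=0}^{n-1}H(\chi\circ t^j)$.

\begin{prop}\label{bounded}
There is a constant $C$ such that, for all large $n$,
\[ |F^{(n)}-n\bar F|\leq C\quad\text{almost everywhere on }\hat Q. \]
\end{prop}

\begin{proof}
In this proof ``bounded'' and $O(1)$ mean bounded independently of $n$ and of
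the character. Let $L_n\subset\tilde L$ be the union of the links
$t^j(X_i\cup X_i'\cup Y_i\cup Y_i')$ over all $i$ and all $0\leq j<n$.

We first construct the piece of $\tilde W$ to be used. Cap off a Seifert
surface of $U$ that misses $L$, obtaining a closed connected surface $S$. It
lies both in $S^1\times S^2$ and in $M$. By topological transversality
\cite[Section 9.5]{FQ}, $S$ bounds a bicollared 3--manifold $R\subset W$ dual
to $\phi$. Since $\phi$ is primitive, we may make $R$ connected by tubing.
Fix compatible lifts of $S$ and $R$. Choose $e$ so that $L_1$ lies between
$t^{-e}S$ and $t^{1+e}S$. Let $W_n$ be the part of $\tilde W$ between
$t^{-e}R$ and $t^{n+e}R$, and let $N_n=\partial W_n$. The Mayer--Vietoris
sequence for $W_n$ and its complement gives
\begin{equation}\label{b2}
b_2(W_n)\leq b_2(\tilde W)+2b_2(R).
\end{equation}

Next we find a surgery description of $N_n$. The lift of $S$ divides $S^3$
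into two compact pieces. By the relative Lickorish--Wallace theorem, $R$ with
the appropriate orientation is obtained from either piece by surgery on a
framed link in its interior. It follows that, for large $n$, the manifold
$N_n$ is surgery on
\[ E_-\cup L_n\cup t^nE_+, \]
where $E_\pm\subset\R\times S^2$ are framed links independent of $n$. They
consist of translates of the two links just mentioned, together with the
finitely many components of $\tilde L$ near each end that lie between
$t^{-e}S$ and $t^{n+e}S$ but are not in $L_n$.

Fix a large $n$, and let $G$ be the image of $H_1(W_n;\Z)$ in $Q$. This is a
finitely generated free abelian group containing the meridians of $L_n$. It
also contains $t^ny_i=t^{n-1}(y_i+u_i)$. Hence $F^{(n)}$ factors through the
torus $\hat G$. All these classes are non--zero, so there is an open set
$\Omega\subset\hat G$ of full measure on which $F^{(n)}$ is continuous and no
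meridian of $L_n$ is sent to zero.

Let $\chi\in\Omega$ have prime order $p$, with $p$ so large that
$H_*(W_n;\Z)$ has no $p$--torsion. By (\ref{betti}) and (\ref{b2}),
\begin{equation}\label{upper}
\sigma(N_n,\chi)=O(1).
\end{equation}

We now evaluate the same invariant by (\ref{surgery}). If $\chi$ vanishes on
the meridian of a component of $E_-$ or $t^nE_+$, erase that component. This
amounts to attaching a 2--handle along the meridian. The character extends
over the handle, so $\sigma$ changes by at most two. After boundedly many
erasures, Theorem \ref{CF} applies.

Translating what remains of $E_-$ to the left, and what remains of $t^nE_+$
to the right, splits both from $L_n$. This takes a bounded number of crossing
changes, all between different components. Therefore the multivariable
signature of the whole link is $\sigma_{L_n}+O(1)$. For the same reason, the
terms of the two sums in (\ref{surgery}) that involve $E_\pm$ have a bounded
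total. The signature of the linking matrix is $c_n+O(1)$, where $c_n$ is the
signature of the linking matrix of $L_n$.

The link $L_n$ is a split union of connected sums of Hopf links and copies of
the knots $J_i$ and $J_i'$. Each of these sums has a C--complex whose clasps
form a tree. The first homology of this complex is carried by Seifert
surfaces for the local knots, which lie in disjoint balls. Thus
\[ \sigma_{L_n}(\omega)=\sum_i\sum_{j=0}^{n-1}
\Big(\sigma_{J_i}(\chi(t^ju_i))+\sigma_{J_i'}(\chi(t^jv_i))\Big). \]
The framings and clasps of $L_n$ supply the other terms of $F^{(n)}(\chi)$,
except for one missing clasp at the end of each chain. We conclude that
\[ \sigma(N_n,\chi)=F^{(n)}(\chi)-c_n+O(1). \]

With (\ref{upper}) this gives $|F^{(n)}(\chi)-c_n|\leq C/2$ for some $C$
independent of $n$ and $\chi$. Characters of large prime order are dense in
$\hat G$, so the inequality holds throughout $\Omega$. The restriction map
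$\hat Q\to\hat G$ preserves Haar measure, so it holds almost everywhere on
$\hat Q$. Integrating gives $|n\bar F-c_n|\leq C/2$, and the proposition
follows.
\end{proof}

\subsection{The Fourier Coefficients}

Here we prove Proposition \ref{obstruction}(a). For $g\in Q$, let $\hat F(g)$
be the coefficient of $e^{2\pi i\chi(g)}$ in the Fourier series of $F$.

\begin{lem}\label{orbit}
Suppose that the elements $t^jg$, $j\in\Z$, are distinct, and that only
finitely many of the $\hat F(t^jg)$ are non--zero. Then
$\sum_j\hat F(t^jg)=0$.
\end{lem}

\begin{proof}
The coefficient of $F^{(n)}-n\bar F$ at $t^lg$ is
$\sum_{j=0}^{n-1}\hat F(t^{l-j}g)$. For all but a bounded number of the
integers $l\in[0,n)$, this is the full sum $\Phi=\sum_j\hat F(t^jg)$.
Bessel's inequality and Proposition \ref{bounded} give
$(n-O(1))|\Phi|^2\leq C^2$. Let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{obstruction}(a)]
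Put $y_i'=-ty_i$. For $i\in I$, both $(x_i,y_i)$ and $(x_i,y_i')$ are bases
of $\Pi$. By (\ref{w}), with the index dropped,
\begin{equation}\label{matrices}
wx=x-ay,\quad wy=bx;\qquad\qquad wx=ay',\quad wy'=y'-bx.
\end{equation}
Let $\mathcal B$ be the family of all bases $t^j(x_i,y_i)$ and
$t^j(x_i,y_i')$, with $i\in I$ and $j\in\Z$, counted with multiplicity. For
$B=(z_1,z_2)\in\mathcal B$, define a lattice and a rational function on $\Pi$
by
\[ \Gamma_B=\Z z_1+\Z z_2,\qquad
\varphi_B(\xi z_1+\eta z_2)=\frac1{\xi\eta}. \]
We have $\saw\theta=-\sum_{l\neq0}e^{2\pi il\theta}/(2\pi il)$. So the
Fourier coefficient of $-4\saw{\chi(z_1)}\saw{\chi(z_2)}$ at $g$ is
$\pi^{-2}\varphi_B(g)$ if $g\in\Gamma_B$ and both coordinates of $g$ are
non--zero, and it is zero otherwise. The last two terms of (\ref{F}) have
this form, for the bases $(x_i,y_i)$ and $(x_i,y_i')$. The first two terms
have Fourier coefficients supported on $\Z u_i$ and $\Z v_i$. For $i\notin I$
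the coefficients of $F_i$ are supported on $Q_i$, which meets $\Pi$ in at
most an eigenline of $t$.

The proof has three steps. We show that the functions $\varphi_B$ cancel, then
that they cancel on each lattice separately, and then we count their poles.

Let $\mathcal L$ consist of the lattices $\Gamma_B$ together with the
lattices $t^j(\Z u_i+\Z wu_i)$ and $t^j(\Z v_i+\Z wv_i)$, for $i\in I$ and
$j\in\Z$. All of them are invariant under $w$, and they form finitely many
orbits under $t$. On $\Pi$ the operator $t$ has determinant $1$ and trace
$2+1/k$. As $|k|\geq2$, its eigenvalues are not algebraic integers, so no
non--zero power of $t$ preserves a lattice. The translates of a lattice are
therefore distinct, and they all have the same covolume. Only finitely many
lattices contain a given lattice with a given index. It follows that {\em
each lattice is contained in only finitely many members of} $\mathcal L$.

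By (\ref{w}), we can choose a positive multiple $D$ of $k$ such that all
members of $\mathcal L$ have the same span over $\Z[1/D]$. Fix one of the
lattices $\Gamma=\Gamma_B$. By (\ref{matrices}), the matrix of $w$ on
$\Gamma$ has diagonal entries $0$ and $1$, so it is not scalar modulo any
prime. By the Chinese remainder theorem there is $g_0\in\Gamma$ such that
$g_0,wg_0$ is a basis of $\Gamma/p\Gamma$ for every prime $p$ dividing $D$.

For every $g\in g_0+D\Gamma$, the subgroup $\Z g+\Z wg$ then has finite index
in $\Gamma$, prime to $D$. In particular $g$ is not an eigenvector of $t$,
and its translates are distinct. If $g$ lies in some
$\Gamma'\in\mathcal L$, then $\Gamma'$ contains this subgroup. It also
contains $D^l\Gamma$ for some $l$, and hence it contains $\Gamma$. Thus
\[ g\in\Gamma'\iff\Gamma\subseteq\Gamma'\qquad
(g\in g_0+D\Gamma,\ \Gamma'\in\mathcal L). \]
So the members of $\mathcal L$ containing $g$ form a finite set that does not
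depend on $g$. After removing finitely many lines from the coset, we may
assume that $g$ lies in none of the groups $\Z t^ju_i$ and $\Z t^jv_i$ with
$i\in I$, and that it has non--zero coordinates in every basis
$B'\in\mathcal B$ with $\Gamma_{B'}\supseteq\Gamma$. Lemma \ref{orbit} now
gives
\[ 0=\pi^2\sum_j\hat F(t^jg)
=\sum_{\Gamma_{B'}\supseteq\Gamma}\varphi_{B'}(g). \]
A coset of a lattice with finitely many lines removed is Zariski dense in
$\Pi$. So the finite sum on the right vanishes as a rational function. This
completes the first step.

This identity holds for each of the lattices $\Gamma=\Gamma_B$. Induction on
the number of such lattices strictly containing $\Gamma$ gives the second
step:
\begin{equation}\label{cancel}
\sum_{\Gamma_B=\Gamma}\varphi_B=0.
\end{equation}

Fix $d\geq2$. Call $(\Gamma,\pm z)$ a {\em $d$--flag} if $z$ and
$z'=d^{-1}wz$ form a basis of the lattice $\Gamma$. Given such a flag, use
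coordinates $g=\xi z+\eta z'$. If $B$ is a basis of $\Gamma$, then
$\varphi_B$ has a pole along $\eta=0$ exactly when $B$ contains $\pm z$.
Interchanging the vectors of $B$, or negating both, does not change
$\varphi_B$. So in that case we may write $B=(z,\epsilon z'+cz)$ with
$\epsilon=\pm1$ and $c\in\Z$. We call $\epsilon$ the sign of $B$ at the flag.
Then
\[ \varphi_B=\frac{\epsilon}{\eta(\xi-c\epsilon\eta)},\qquad
(\eta\,\varphi_B)\big|_{\eta=0}=\frac\epsilon\xi. \]
By (\ref{cancel}), the signs of the bases in $\mathcal B$ at any one
$d$--flag sum to zero.

Translation by $t$ preserves signs, and it acts freely both on flags and on
$\mathcal B$. Summing over one flag from each orbit, we find that the total
of the signs over all $d$--flags of the bases $(x_i,y_i)$ and $(x_i,y_i')$,
$i\in I$, is zero.

These signs can be read from (\ref{matrices}). In the lattice with basis
$(x,y)$, the vector $wx$ is primitive, so $x$ gives no $d$--flag. The vector
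$y$ gives one exactly when $|b|=d$, and its sign is $\sgn b$. In the lattice
with basis $(x,y')$, the vector $wy'$ is primitive, so $y'$ gives no
$d$--flag. The vector $x$ gives one exactly when $|a|=d$, and its sign is
$\sgn a$. The $i$th summand therefore contributes $\nu_d(a_i,b_i)$.
\end{proof}

\subsection{The Mean Value}

\begin{proof}[Proof of Proposition \ref{obstruction}(b)]
Put $H=\sum_{i\in I}F_i$, which we regard as a function on the dual
$\hat\Pi$. Average over the subgroup of characters that vanish on $\Pi$. This
operation keeps exactly the Fourier coefficients at elements of $\Pi$,
commutes with $t$, and does not increase the essential supremum. Since
$Q_i\cap\Pi=0$ for $i\notin I$, it takes $F-\bar F$ to $H-\bar H$.
Proposition \ref{bounded} gives
\begin{equation}\label{H}
|H^{(n)}-n\bar H|\leq C\quad\text{almost everywhere}.
\end{equation}

As $k>0$, the roots of $\Delta_k$ are real and positive. As $\Pi$ is simple,
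there is an injective $\Q$--linear map $\lambda\colon\Pi\to\R$ with
$\lambda(tg)=\tau\lambda(g)$, where $\tau$ is one of these roots. Let
$\chi_\delta$ be $\delta\lambda$ modulo $\Z$. Each signature function
$\sigma_J$ vanishes near $\theta=0$. So for fixed $n$ and small $\delta>0$,
the function $H^{(n)}$ is continuous at $\chi_\delta$, and (\ref{H}) holds at
that point.

Let $\delta\to0$. We have $f_{a,J}(\theta)\to\sgn a$ as $\theta\to0$ from
either side. The first two terms of (\ref{F}) therefore cancel in the limit,
because $a_ib_i<0$. The last two terms also cancel, because $\lambda(y_i)$
and $\lambda(ty_i)$ have the same sign. The same applies to each translate,
so $H^{(n)}(\chi_\delta)\to0$. Hence $|n\bar H|\leq C$ for all large $n$, and
$\bar H=0$.

It remains to compute $\bar F_i$ for $i\in I$. For non--zero $g\in Q$, the
value $\chi(g)$ is uniformly distributed. For non--zero integers $l$ and
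$l'$, the Fourier series of $\saw\theta$ gives
\[ \int_0^1\saw{l\theta}\saw{l'\theta}\,d\theta
=\frac{\gcd(l,l')^2}{12\,l\,l'}. \]
So $f_{a,J}$ has mean $\frac13(a+1/a)+\rho(J)$.

If $4k+1$ is not a square, then $\Pi$ is a plane. The pairs $(x,y)$ and
$(x,ty)$ are bases of it, and the last two terms of (\ref{F}) have mean zero.
If $k=m(m-1)$, then $\Pi$ is a line, on which $w$ acts as the integer $m$ or
$1-m$. Since $x=-au$, $y=(w-1)u$ and $ty=wu$, the last two terms have total
mean
\[ \frac13\left(\frac{\gcd(a,w-1)^2}{a(w-1)}
-\frac{\gcd(a,w)^2}{aw}\right), \]
which is the same for both values of $w$. In either case
$\bar F_i=r(a_i,b_i)+\rho(J_i)+\rho(J_i')$, as required.
\end{proof}

\subsection{Example: The Knot $T_{11}$}

After the figure--eight knot, the first of the twelve exceptions in
\cite{D2} is $T_{11}$. We follow the argument for a positive multiple of
$T_{11}(J)$, where $J$ is any knot. Here $4k+1=45$, so if a filling existed,
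every summand would map onto a plane in $Q$.

Since $a=-1$, we have $x=u$, and the bases $(x,y)$ and $(x,y')$ both span the
lattice $\Z u+\Z wu$. At $g=\xi u+\eta\,wu$ they contribute
\[ \frac1{(\xi+\eta)\eta}-\frac1{\xi\eta}=-\frac1{\xi(\xi+\eta)}. \]
There are two poles, along $y$ and along $ty$. As $wy=11x$, the first is an
$11$--flag with sign $+1$. Each summand produces one such flag up to
translation, and none produces the opposite sign, so (\ref{cancel}) fails.
The companion $J$ changes the Fourier coefficients only at multiples of $v$,
and cannot remove the pole. Thus no positive multiple of $T_{11}(J)$ is
rationally slice.

The same rational function appears for the figure--eight knot. There,
however, $t$ preserves the lattice, and the pole along $ty$ cancels against a
pole of the next translate. This is the reason for the hypothesis $|k|\geq2$
in Proposition \ref{obstruction}(a).

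\end{document}
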